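# Continuation in analytic dynamics: attractor chains and the complexity of conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Topological conjugacy of real-analytic diffeomorphisms is studied through the continuation of attractors. We construct a family of analytic diffeomorphisms of the two-sphere, parametrized by the countable linear orders, whose attractor sheaf records the order in each stalk. Two members of the family are conjugate exactly when their orders are isomorphic. The family is then transferred to every closed manifold of dimension at least three. On all these manifolds topological conjugacy is therefore not a Borel relation, even among analytic Kupka–Smale diffeomorphisms with finitely many periodic points. For these manifolds this answers two questions of Gorodetski.

## 1 Introduction

A central aim of the qualitative theory of dynamical systems is to decide when two systems are the same. Smale [19] proposed to classify the diffeomorphisms of a closed manifold up to topological conjugacy. Descriptive set theory can show that such a programme must fail. If conjugacy is not a Borel relation, then no Borel assignment of numerical invariants is complete, and no Borel procedure decides whether two given systems are conjugate.

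Hjorth [12] showed that conjugacy of interval homeomorphisms is as complicated as isomorphism of countable linear orders, which is not Borel by the work of Friedman and Stanley [9]. Foreman and Gorodetski [8] proved that conjugacy of $C^\infty$ diffeomorphisms is not Borel in dimension at least five. They, and independently Vejnar, later extended this to all manifolds, cf. the introduction of [17]. The construction in [8] rests on $C^\infty$ surgery, which has no analytic counterpart. This led Gorodetski to the following problems for a closed manifold $M$ of dimension at least two [3, Questions 1.1 and 1.2]:

*Is topological conjugacy Borel on $\mathrm{Diff}^\omega(M)$? Is it Borel on the Kupka–Smale diffeomorphisms?*

In the analytic category, Banerjee and Kunde [2] obtained an anti-classification theorem for measure isomorphism, which is a different relation.

Our focus on attractors follows the continuation theory of Dowling, Kalies and Vandervorst [6]. They organize the attractor lattices of all systems into an étalé space whose local sections come from attracting neighborhoods. Since an attracting neighborhood survives every small perturbation, attractors can be installed one after another by perturbations that are not localized at all. In this way continuation takes over the role of bump functions. We use the persistence of attracting blocks and the conjugacy invariance of attractors.

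The difficulty is to find room for infinitely many attractors, nested in an arbitrary way. New attractors branch off a degenerate invariant circle, which we call a *seed*. An analytic seed has finite order, and each branching uses up part of that order. The main step is to show that the order can be regenerated by an arbitrarily small analytic perturbation, without creating any new recurrence. Two earlier ideas enter here. We move the rotation number through a sequence of resonances, as in the method of Anosov and Katok [1]. At each resonance we perturb a Riccati equation all of whose solutions are periodic, as Lins Neto [15] did to produce Abel equations with many periodic solutions.

Section 2 sets up a space of analytic skew products on the sphere. Section 3 describes their attractors and shows that bifurcations are confined to the seeds. Section 4 regenerates and splits seeds. Section 5 iterates these operations over the compact space $\mathrm{LO}$ of linear orders on $\mathbb N$.

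**Theorem** (cf. Thm. 5.1 and Props. 5.2, 5.3). *There is a continuous family $g_L$, $L\in\mathrm{LO}$, of analytic diffeomorphisms of $S^2$ such that $g_L$ and $g_{L'}$ are topologically conjugate if and only if $L\cong L'$.*

Section 6 places this family on an invariant sphere in a manifold of higher dimension. We give $\mathrm{Diff}^\omega(M)$ the Borel structure it inherits as an $F_\sigma$ subset of $\mathrm{Diff}^\infty(M)$.

**Theorem** (cf. Thm. 6.3). *Let $M$ be the two-sphere or a closed connected real-analytic manifold of dimension at least three. Then topological conjugacy is not Borel on $\mathrm{Diff}^\omega(M)$. The same holds on the set of analytic Kupka–Smale diffeomorphisms with finitely many periodic points.*

Closed surfaces other than the sphere are not covered, cf. Remark 6.4.

## 2 Spaces of analytic skew products

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. An angle $\alpha$ is called rational, irrational or Diophantine if $\alpha/2\pi$ is. We write points of $S^2$ as $(z,y)$ with $z=\sqrt{1-y^2}\,e^{i\theta}$.

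**Definition 2.1.** Let $u$ be a $C^1$-small analytic function on $S^2$ that is positive at both poles. The *skew product* with *rotation* $\alpha$ and *drift* $u$ is
$$g(\theta,y)=(\theta+\alpha,\,g_\theta(y)),\qquad g_\theta(y)=y+(1-y^2)\,u(\theta,y).$$

The map $g$ sends $z$ to $e^{i\alpha}z\,(1-2yu-(1-y^2)u^2)^{1/2}$, so it is an analytic diffeomorphism of $S^2$. The north pole $y=1$ is a hyperbolic sink and the south pole is a hyperbolic source.

Our base point $g_*$ is the time-one map of $\beta y^4(1-y^2)\partial_y$, for a small $\beta>0$. It has rotation $0$ and drift $u_*(y)=\beta y^4(1+O(\beta))$, which is holomorphic for $|y|<2$. All skew products below are close to $g_*$.

The complexification of $S^2$ is $Q=\{(z,w,y)\in\mathbb C^3: zw=1-y^2\}$. Where $|\mathrm{Re}\,y|<1/2$ it has the coordinates $(\theta,y)$, with $z,w=\sqrt{1-y^2}\,e^{\pm i\theta}$.

**Lemma 2.2.** *There are a rectangle $D_0=\{|\mathrm{Re}\,y|<1/2,\ |\mathrm{Im}\,y|<b\}$ and an increasing family of Stein open sets $\Omega_\rho\subset Q\cap\{|y|<2\}$, $\rho\ge1$, containing $S^2$ and invariant under the real structure, such that*
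$$\Omega_\rho\cap\{|\mathrm{Re}\,y|<1/2\}=\{|\mathrm{Im}\,\theta|<\rho\}\times D_0 .$$

*Proof.* The function $h(y)=\frac12\log|1-y^2|$ is strictly concave on $(-1,1)$. Let $\ell$ be the affine function that agrees with $h$ at $0.6$ and $0.8$. Then $\ell(0.55)>h(0.55)$, $\ell(0.7)<h(0.7)$, and $\ell>h-1$ on $[0.55,1)$. On $D=\{|\mathrm{Re}\,y|<1.1,\ |\mathrm{Im}\,y|<b\}$ put
$$\psi(y)=\begin{cases}h(y)&|\mathrm{Re}\,y|\le0.55,\\ \min\{h(y),\ell(|\mathrm{Re}\,y|)\}&0.55\le|\mathrm{Re}\,y|\le0.7,\\ \ell(|\mathrm{Re}\,y|)&|\mathrm{Re}\,y|\ge0.7.\end{cases}$$
For small $b$ the function $\psi$ is locally a minimum of harmonic functions, hence superharmonic. Define $\Omega_\rho$ by the conditions $y\in D$ and $\max(|z|,|w|)\,e^{-\psi(y)}<e^\rho$. This is a sublevel set of a continuous plurisubharmonic function on the Stein manifold $Q\cap\{y\in D\}$, so it is Stein. The other properties are immediate. ∎

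Fix a compact neighborhood of $S^2$ in $\Omega_1$, and let $\|\cdot\|$ be the supremum norm on it. For skew products with holomorphic drift set $d(g,g')=|\alpha-\alpha'|+\|u-u'\|$. Convergence for $d$ implies $C^\infty$ convergence, and a Cauchy sequence has an analytic limit.

## 3 Continuation of attractors

Let $f$ be a homeomorphism of a compact space. A closed set $U$ is an *attracting block* if $f(U)\subset\operatorname{int}U$, and then $\omega_f(U)=\bigcap_{j\ge0}f^j(U)$ is an *attractor* [5, 13]. An attractor contains every point whose backward orbit accumulates on it. For fixed $U$, the systems for which $U$ is an attracting block form an open set. Over this set $f\mapsto\omega_f(U)$ is a section of the étalé space of attractors [6]. For skew products these sections have a simple description.

### 3.1 Barriers

**Definition 3.1.** A *graph* is a continuous function $\gamma\colon\mathbb T\to(-1,1)$, identified with a curve in $S^2$. A $g$-invariant graph is a *circle*. A graph $\gamma$ is a *positive barrier* if $g(\gamma)>\gamma$ everywhere, and a *negative barrier* if $g(\gamma)<\gamma$ everywhere. The union of all barriers is the *transient set* $\mathrm{Tr}(g)$.

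A barrier bounds a polar cap that is an attracting block. Transient points are therefore wandering, and no barrier meets a circle. If $\gamma$ is a barrier for $g$, then $\gamma+t$ is a barrier for $g'$ whenever $t$ is small and $g'$ is close to $g$. Hence $\mathrm{Tr}(g)$ is open, and

$$\text{every compact subset of }\mathrm{Tr}(g)\text{ lies in }\mathrm{Tr}(g')\text{ for all }g'\text{ close to }g.\tag{3.1}$$

A *gap* is an open annulus contained in $\mathrm{Tr}(g)$ and bounded by two circles, or by a circle and a pole.

**Lemma 3.2.** *All barriers in a gap have the same sign. If $\gamma$ is one of them, then $g^j(\gamma)$ converges uniformly to one end of the gap as $j\to\infty$, and to the other end as $j\to-\infty$.*

*Proof.* A gap contains no recurrent point, so no half-orbit stays in a compact part of it. If a positive and a negative barrier met, the forward orbit of a common point would stay between them. Thus the two signs define disjoint open subsets of the gap, and only one occurs, say the positive one.

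If a point $x$ of the gap lay above all $g^j(\gamma)$, its backward orbit would stay between $\gamma$ and a barrier through $x$. So $g^j(\gamma)$ increases to the upper end, uniformly by Dini's theorem. Negative times are treated in the same way. ∎

### 3.2 Seeds and tame systems

A circle $c$ is *hyperbolic* if there is a continuous $w\colon\mathbb T\to(0,\infty)$ such that $g_\theta'(c(\theta))\,w(\theta)/w(\theta+\alpha)$ is everywhere less than $1$ (*attracting*) or everywhere greater than $1$ (*repelling*).

**Definition 3.3.** Let the drift of $g$ be holomorphic on $\Omega_\rho$ for some $\rho>1$. A *seed of order $m$*, with $m$ even, is a circle $c$ together with a *chart* $\eta$ such that:

1. $c$ extends to a holomorphic map $\{|\mathrm{Im}\,\theta|<\rho\}\to D_0$;
2. $\eta$ is holomorphic near the complex graph of $c$, is real at real points, and vanishes on this graph; moreover $\partial_y\eta$ is nonzero on the graph and positive at its real points;
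3. in the coordinates $(\theta,\eta)$ the fibre maps read $\eta\mapsto\eta+\eta^mU(\theta,\eta)$, with $U(\theta,0)>0$ for real $\theta$.

We call $g$ *tame* if $S^2\setminus\mathrm{Tr}(g)$ consists of the poles, finitely many hyperbolic circles, and finitely many seeds with pairwise disjoint complex graphs.

We decrease $\rho$ freely, always keeping $\rho>1$. For every $\alpha$, the skew product with drift $u_*$ is tame, with the single seed $y=0$ of order four.

**Lemma 3.4** (Continuation). *Let $g$ be tame. Around its seeds choose disjoint closed annuli $N_i$, bounded by graphs and meeting no other circle. Let $g'$ be a skew product close to $g$. Then outside $\bigcup\operatorname{int}N_i$ the non-transient set of $g'$ consists of the poles and of one hyperbolic circle, of the same type, near each hyperbolic circle of $g$.*

*Proof.* Near the poles the drift of $g'$ is positive, so horizontal curves are barriers.

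Near an attracting circle use the coordinate $(y-c(\theta))/w(\theta)$. On a fixed annulus, $g'$ contracts the fibres uniformly and maps the annulus into itself. The graph transform gives a unique circle $c'$ there, and the graphs $c'+tw$ with small $t\ne0$ are barriers. They cover a fixed smaller annulus minus $c'$. For a repelling circle use the inverse map.

What remains is a compact subset of $\mathrm{Tr}(g)$, to which (3.1) applies. ∎

## 4 Analytic unfoldings of seeds

### 4.1 Interpolation in families

We use Cartan's Theorem B in the following form: if $\mathcal I$ is a coherent ideal sheaf on a Stein manifold, then every section of $\mathcal O/\mathcal I$ lifts to a global holomorphic function.

**Lemma 4.1.** *Let $g$ be tame with rotation $\alpha$ and seeds $(c_i,\eta_i)$. Suppose the following data are given, holomorphic in a parameter $t\in\mathbb C^k$ near $0$ and real for real arguments:*

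- *an angle $\alpha(t)$ with $\alpha(0)=\alpha$;*
- *holomorphic fibre maps $\phi_{i,t}(\theta,\eta)$, defined over the strip for small $\eta$, with $\phi_{i,0}$ the expression of $g$ in the chart $\eta_i$;*
- *monic polynomials $P_{i,t}(\eta)$ with $P_{i,0}=\eta^{n_i}$.*

*Then for small real $t$ there are skew products $g_t$ with rotation $\alpha(t)$ and $g_0=g$, whose drift is jointly holomorphic in $t$ and on some $\Omega_{\rho'}$, $\rho'>1$. In the chart $\eta_i$ the map $g_t$ reads $\phi_{i,t}+P_{i,t}R_{i,t}$, where $R_{i,t}$ is holomorphic in all variables and $R_{i,0}=0$.*

*Proof.* Fix $1<\rho'<\rho$. In the coordinate $y$ the map $\phi_{i,t}$ has a drift $u_{i,t}$. It is holomorphic near the graph of $c_i$ over $|\mathrm{Im}\,\theta|\le\rho'$, for $t$ in a small polydisc $\Delta$. Write $u_{i,t}-u=\sum_jt_jv_{i,j}$.

For small $\Delta$ the zeros of $P_{i,t}(\eta_i)$ stay close to the graph of $c_i$. By Lemma 2.2 they form disjoint closed subsets of $\Omega_{\rho'}\times\Delta$. So these functions define a coherent ideal $\mathcal I$ on this Stein manifold. Theorem B gives global functions $v_j$ with $v_j\equiv v_{i,j}$ modulo $\mathcal I$ for all $i$. Averaging with the complex conjugate makes them real.

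Take $u+\sum_jt_jv_j$ as the drift. The congruence is preserved when the image point is expressed in the chart. ∎

**Lemma 4.2** (Normalization). *Let $g$ be tame with Diophantine rotation $\alpha$ and seeds of order four. There are charts and real polynomials $\xi_i(\eta)=\eta^4+O(\eta^5)$ with the following property. For every $\alpha'$ near $\alpha$ there is a tame $g'$ with rotation $\alpha'$ and the same seeds, reading*
$$\eta\mapsto\exp(\xi_i)(\eta)+O(\eta^{15})\tag{4.1}$$
*at the $i$-th seed, and $d(g,g')\to0$ as $\alpha'\to\alpha$. Here $\exp(\xi_i)$ is the time-one map of $\xi_i\partial_\eta$.*

*Proof.* Replacing $\eta$ by $\eta+a(\theta)\eta^j$ adds $a(\theta+\alpha)-a(\theta)$ to the coefficient of $\eta^j$ and keeps the lower coefficients. As $\alpha$ is Diophantine, this replaces the coefficient by its mean, at an arbitrarily small cost in $\rho$. Do this for $j=4,\dots,14$, and rescale $\eta$ so that the coefficient of $\eta^4$ is $1$. A jet tangent to the identity is the time-one map of a jet of a vector field, so $g$ has the form (4.1).

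Now apply Lemma 4.1 with $\alpha(t)=\alpha+t$, $\phi_{i,t}=\phi_{i,0}$ and $P_{i,t}=\eta^{15}$. The remainder in (4.1) is uniform in $t$. So the nonzero levels of $\eta$ are barriers on a fixed neighborhood of the seed, and Lemma 3.4 shows that $g_t$ is tame. ∎

### 4.2 Regeneration

Near a resonance the dynamics at a seed is governed by a periodic differential equation.

**Lemma 4.3.** *There is $\varepsilon>0$ such that the following holds for every real polynomial $\xi(\eta)=\eta^4+\eta^5\xi^1(\eta)$. For small $\delta\ge0$ there is a trigonometric polynomial $e_\delta$ of degree at most $10$, continuous in $\delta$, such that the equation*
$$Y'=F_\delta(s,Y):=Y^2\sin s+\varepsilon\bigl(Y^4+e_\delta(s)Y^3+\delta Y^5\xi^1(\delta Y)\bigr)\tag{4.2}$$
*has two properties.*

1. *There are $\kappa_\delta>0$ and a polynomial $W_\delta(s,Y)=Y+O(Y^2)$ in $Y$ whose coefficients are trigonometric polynomials, both continuous in $\delta$, such that $W'=\kappa_\delta W^{14}+O(W^{15})$ along solutions.*
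2. *Every point $(s_0,Y_0)$ with $Y_0\neq0$ lies on the graph of a $2\pi$-periodic $C^1$ function $\gamma$ with $\gamma'<F_0(s,\gamma)$.*

*Proof.* For now let $\varepsilon$, $\delta$ and $e$ be free parameters, with $e$ in the span of $1,\cos s,\dots,\cos10s$.

*The period map.* Substitute $Y=z/(1+z\cos s)$, where $|z|<1$. The equation becomes
$$z'=\varepsilon z^2\bigl(Y^2+eY+\delta Y^3\xi^1(\delta Y)\bigr).$$
Its period map is $z+\varepsilon\Delta(z;e,\varepsilon,\delta)$, where $\Delta=O(z^3)$ is analytic and
$$\Delta(z;e,0,0)=z^2\int_0^{2\pi}(Y^2+eY)\,ds ,$$
with $z$ held constant in the integral. The contribution of $e$ to the coefficient of $z^{j+3}$ is $(-1)^j\int e\cos^js\,ds$. Hence the eleven coefficients of $z^3,\dots,z^{13}$ depend on $e$ through an affine isomorphism.

Let $\sigma=(1-\cos10s)/\sin s$, an odd trigonometric polynomial of degree $9$, and put $e^*=\sigma'$. For constant $z$ we have $\partial_sY=Y^2\sin s$, so $\partial_s(\sigma Y)=e^*Y+(1-\cos10s)Y^2$. Therefore
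$$\Delta(z;e^*,0,0)=z^4\int_0^{2\pi}\frac{\cos10s}{(1+z\cos s)^2}\,ds=z^4\sum_{j\ge0}(j+1)(-z)^j\int_0^{2\pi}\cos10s\,\cos^js\,ds .$$
The last integral is positive for even $j\ge10$ and zero otherwise. So $\Delta(z;e^*,0,0)/z^{14}$ is positive on $(-1,1)$.

By the implicit function theorem there is $e(\varepsilon)$, tending to $e^*$, with $\Delta(z;e(\varepsilon),\varepsilon,0)=z^{14}\Delta_1(z,\varepsilon)$. On each compact subset of $(-1,1)$ we have $\Delta_1>0$ for small $\varepsilon$.

*No other periodic solutions.* We claim that for $\delta=0$, $e=e(\varepsilon)$ and small $\varepsilon>0$, the only $2\pi$-periodic solution is $Y=0$. Suppose there are nonzero ones $Y_n$, with $\varepsilon_n\to0$. They never vanish, and $x_n=1/Y_n-\cos s$ satisfies
$$x_n'=-\varepsilon_n\bigl(Y_n^2+e(\varepsilon_n)Y_n\bigr).$$
Integration over a period gives $\|Y_n\|_{L^2}\le\|e(\varepsilon_n)\|_{L^2}$, and thus $\int|x_n'|\to0$. Along a subsequence, $x_n$ tends uniformly to a constant $x\in[-\infty,\infty]$. By Fatou's lemma $\int(x+\cos s)^{-2}ds<\infty$, so $|x|>1$. Then the nonzero periodic solutions $z_n=1/x_n$ stay in a compact subset of $(-1,1)$. This contradicts $\Delta_1>0$.

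Fix such an $\varepsilon$. For small $\delta$ the implicit function theorem gives $e_\delta$, with $e_0=e(\varepsilon)$, for which the period map has the form $Y+cY^{14}+O(Y^{15})$ with $c>0$.

*Property 1.* Replacing $W$ by $W+a(s)W^j$ adds $a'$ to the coefficient of $W^j$ and keeps the lower ones. We thereby make the coefficients of orders $2,\dots,14$ constant. Comparison with the period map shows that they vanish below order $14$ and that the last one is positive.

*Property 2.* Choose $R$ with $F_0>0$ for $|Y|\ge R$. Let $\tilde F=\min(F_0,C)$, where $C$ exceeds the maximum of $F_0$ on $|Y|\le R$. A periodic solution of $Y'=\tilde F$ attains its extreme values where $\tilde F=0$. So it lies in $|Y|<R$, solves (4.2), and vanishes. The period map of $\tilde F$ from time $s_0$ thus moves every $Y\ne0$ upward, since it does so near $0$.

Now solve $\gamma'=\tilde F(s,\gamma)-\mu\gamma^2/(1+\gamma^2)$ with $\gamma(s_0)=Y_0$. For $\mu=0$ we get $\gamma(s_0+2\pi)>Y_0$. For large $\mu$ the right-hand side is negative off $\gamma=0$, so $\gamma(s_0+2\pi)<Y_0$. An intermediate $\mu>0$ gives the required function. ∎

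**Proposition 4.4** (Regeneration). *Let $g$ be tame with rotation $2\pi p/q$, and of the form (4.1) at its seeds. For every small $\tau>0$ there is a tame $g^\tau$ with rotation $(2\pi p+\tau)/q$ whose seeds are the same circles, now of order $14$. Moreover $d(g^\tau,g)\to0$ as $\tau\to0$.*

*Proof.* Let $\Phi_i(\theta,\cdot)$ be the map that advances solutions of
$$\frac{d\eta}{dt'}=\xi_i(\eta)+a\sin(s)\,\eta^2+E_i(s)\,\eta^3,\qquad s=q\theta+\tau t',\tag{4.3}$$
from $t'=0$ to $t'=1$. The parameters are $\tau$, $a$ and the coefficients of trigonometric polynomials $E_i$ of degree at most $10$. Apply Lemma 4.1 with rotation $(2\pi p+\tau)/q$, with $P_{i,t}=\eta^{15}$, and with $\phi_{i,t}=\Phi_i+\phi_{i,0}-\exp(\xi_i)$. The resulting maps read $\Phi_i+O(\eta^{15})$, uniformly for small parameters.

We specialize to
$$\delta=(\varepsilon\tau)^{1/3},\qquad a=\delta^2/\varepsilon,\qquad E_i=\delta\,e_\delta ,$$
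where $e_\delta$ is given by Lemma 4.3 for $\xi_i$. All parameters tend to $0$ with $\tau$. Call the resulting map $g^\tau$.

In the variable $Y=\eta/\delta$, equation (4.3) becomes (4.2). So $g^\tau$ advances $s=q\theta$ by $\tau$ modulo $2\pi$ and moves $Y$ along the solution of (4.2), up to an error
$$O(\delta^{14}Y^{15})=\tau\cdot O(\delta^{11}Y^{15}).$$
We check that all points with $0<|\eta|\le r$ are transient, for some $r$ independent of $\tau$. There are three zones.

*Inner zone.* By Property 1, $g^\tau$ changes $W_\delta$ by $\tau(\kappa_\delta W^{14}+O(W^{15}))$, uniformly in $\delta$. So the circle is a seed of order $14$ in the chart $W_\delta(q\theta,\eta/\delta)$. The nonzero levels of this chart are barriers, and they cover $0<|Y|\le r_1$ for some fixed $r_1>0$.

*Outer zone.* For large $R$ and small $r$, the right-hand side of (4.3) lies between $\eta^4/2$ and $2\eta^4$ whenever $R\delta/2\le|\eta|\le2r$. The error $O(\eta^{15})$ is negligible in comparison. So the levels of $\eta$ are barriers for $R\delta\le|\eta|\le r$.

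*Middle zone.* By Property 2 and compactness, $\{r_1\le|Y|\le R\}$ is covered by a bounded family of periodic curves with $F_0(s,\gamma)-\gamma'\ge\mu_0>0$. One may take small vertical translates of finitely many curves. For small $\delta$, the time-$\tau$ advance of (4.2) lifts each curve above itself by at least $\mu_0\tau/2$, while the error is $o(\tau)$. So these curves are barriers.

By Lemma 3.4, $g^\tau$ is tame. ∎

### 4.3 Splitting

Let the letter $\mathsf s$ stand for a seed of order four. Let $\mathsf H$ stand for a *pair*, that is, an attracting circle with a repelling circle next above it.

**Proposition 4.5** (Splitting). *Let $g$ be tame with seeds of order $14$, and assign to each seed one of the words $\mathsf{HsHsH}$ and $\mathsf{HHsHHH}$. Then arbitrarily close to $g$ there is a tame map with the same rotation in which each seed is replaced by the circles of its word, read from south to north. These circles lie arbitrarily close to the seed.*

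*Proof.* Give $\mathsf H$ the multiplicities $1,1$ and $\mathsf s$ the multiplicity $4$. Each word yields a list $(m_j)$ with sum $14$. If the seed reads $\eta+\eta^{14}U$, apply Lemma 4.1 with
$$P_t(\eta)=\prod_j(\eta-jt)^{m_j},\qquad\phi_t=\eta+P_tU .$$
The new fibre maps read $\eta+P_t(\eta)(U+O(t))$.

For small $t>0$ the levels $\eta=jt$ are circles, and the other levels in a fixed neighborhood are barriers with the sign of $P_t$. Simple roots give hyperbolic circles, arranged in pairs. Near a fourfold root $P_t$ is nonnegative, so this root is a seed of order four with chart $\eta-jt$. The new complex graphs are disjoint. Lemma 3.4 completes the proof. ∎

## 5 Parametrized systems over the space of linear orders

### 5.1 Realization

For $L\in\mathrm{LO}$ let $\mathbb Z\cdot L$ be obtained from $L$ by replacing each element with a copy of $\mathbb Z$, called its *block*. We also refer to the end pieces of $\omega+\mathbb Z\cdot L+\omega^*$ as blocks.

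**Theorem 5.1.** *In every neighborhood of $g_*$ there is a continuous family of skew products $g_L$, $L\in\mathrm{LO}$, with a common irrational rotation, such that $S^2\setminus\mathrm{Tr}(g_L)$ consists of:*

1. *the two poles;*
2. *pairs of hyperbolic circles, ordered from south to north as $\omega+\mathbb Z\cdot L+\omega^*$;*
3. *one circle $c_I$ for each initial segment $I$ of $L$, lying above the block $\omega$ and the blocks of $I$, and below all other blocks.*

*Proof.* To each linear order $\lambda$ on $\{0,\dots,n-1\}$ we attach a tame map $g_\lambda$. Its rotation $\alpha_n$ is Diophantine and depends only on $n$. Its seeds have order four and are indexed, from south to north, by the initial segments of $\lambda$. For $n=0$ take the drift $u_*$ and a small Diophantine $\alpha_0$.

Suppose the maps of stage $n$ are given. Around their seeds choose annuli $N_{\lambda,I}$ as in Lemma 3.4, of vertical thickness less than $2^{-n}$, and inside the annuli of the previous stage. Choose $r_n>0$ so that:

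- Lemma 3.4 holds within distance $r_n$ of each $g_\lambda$;
- $r_n\le r_{n-1}/4$, and $r_0$ is small enough for the given neighborhood;
- $\alpha_n$ is at distance more than $r_n$ from the $n$-th rational angle in a fixed enumeration.

Let $\lambda'$ extend $\lambda$ by the element $n$. Exactly one initial segment of $\lambda$ gives rise to two initial segments of $\lambda'$. Assign $\mathsf{HsHsH}$ to its seed and $\mathsf{HHsHHH}$ to the others. Apply Lemma 4.2 with a rational $\alpha'$, then Proposition 4.4, and then Proposition 4.5. There are finitely many $\lambda'$, so $\alpha'$ and $\tau$ can be chosen in common, with $\alpha_{n+1}$ Diophantine. We obtain $g_{\lambda'}$ within distance $r_n/2$ of $g_\lambda$, with the new circles inside the annuli $N_{\lambda,I}$.

Let $g_L=\lim_n g_{L|n}$. This map is analytic, depends continuously on $L$, and lies within $r_n$ of $g_{L|n}$. Its rotation $\lim\alpha_n$ is irrational.

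An initial segment $I$ of $L$ is the same as a compatible sequence of initial segments of the orders $L|n$. The corresponding nested annuli shrink to a graph $c_I$. This graph is a uniform limit of seeds, so it is $g_L$-invariant. Any point on none of these graphs lies outside the annuli of some stage. By Lemma 3.4 it is a pole, is transient, or lies on the continuation of a hyperbolic circle of that stage.

Finally, when the element $n$ is added, one pair appears between the two seeds that it separates. Every later stage adds pairs on both sides of the pairs already between these seeds. This produces the block of $n$. The two end blocks grow on one side only. ∎

In the language of [6], each attracting circle created at stage $n$ defines a section of the attractor sheaf over the clopen set of orders extending $L|n$. We shall see that the germs of these sections at $L$ determine $L$.

### 5.2 Attractor chains and conjugacy

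The union of the poles and circles of $g_L$ is closed, and its complement is a union of gaps. By Theorem 5.1 no circle $c_I$ has an immediate neighbor. So every gap is bounded by hyperbolic circles or poles, which determine its sign, and the gaps are dense in every fibre.

**Proposition 5.2.** *If $L\cong L'$, then there is a homeomorphism $h$ of $S^2$ with $hg_L=g_{L'}h$ that fixes the poles. If both maps are close to $g_*$, then $h$ can be taken close to the identity on the cap $\{y\ge3/5\}$.*

*Proof.* An isomorphism of the orders induces an increasing bijection $c\mapsto c'$ between the circles that preserves their types. It matches gaps of equal sign. Put $h(\theta,c(\theta))=(\theta,c'(\theta))$.

In corresponding gaps choose barriers $\gamma$ and $\gamma'$. Map the annulus between $\gamma$ and $g_L(\gamma)$ onto the annulus between $\gamma'$ and $g_{L'}(\gamma')$, affinely on each fibre. Since the rotations agree, this extends by the dynamics to a conjugacy between the gaps, by Lemma 3.2.

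The resulting map is an increasing bijection on each fibre, and it is continuous in the gaps. A point of a circle can be enclosed, in its fibre, between gap points whose images are arbitrarily close to each other. Monotonicity then gives continuity at that point. Continuity at the poles follows from Lemma 3.2.

In the northern gap choose $\gamma=\gamma'=3/5$. Then $h$ is close to the identity on any bounded number of fundamental domains. The remaining ones lie close to the pole for both maps. ∎

For a homeomorphism $f$ of a compact space, let $A(f)$ be the intersection of all attractors that contain every infinite minimal set. Let $\mathsf{Ch}(f)$ be the set of connected attractors of $f|_{A(f)}$ that contain a fixed point, ordered by reverse inclusion. A conjugacy preserves both objects.

**Proposition 5.3.** *The set $A(g_L)$ is the closed cap above the lowest circle, and $\mathsf{Ch}(g_L)\cong\omega+\mathbb Z\cdot L+\omega^*$. This order determines $L$ up to isomorphism.*

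*Proof.* The infinite minimal sets are the circles. The cap above the lowest circle is an attractor. An attractor containing all circles contains every gap in this cap, because backward orbits in these gaps converge to circles. This identifies $A(g_L)$.

Let $E\in\mathsf{Ch}(g_L)$ be different from the north pole, and let $c$ be the lowest circle that it meets. By connectedness and minimality, $E$ contains all circles above $c$, and hence all gaps above $c$. It meets no gap below $c$, since the closure of an orbit in such a gap contains both bounding circles. So $E$ is the cap above $c$.

The circle $c$ is not repelling, for then $E$ would contain the gap below it. It is not some $c_I$, for then other circles would accumulate on $E$ from below. Conversely, the cap above an attracting circle is an attractor. The north pole adds a last element, which is absorbed by $\omega^*$.

Identifying elements with only finitely many others between them turns this order into $1+L+1$. ∎

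## 6 Manifolds of dimension at least three

### 6.1 A model system

Let $n=\dim M\ge3$. Identify $S^2$ minus the south pole with $\mathbb R^2$ by stereographic projection, with the north pole at $b=0$ and the equator at $|b|=1$. The vector field defining $g_*$ becomes $-\varphi(|b|^2)\,b$, where $\varphi(t)=\beta\bigl(\frac{1-t}{1+t}\bigr)^4$.

Write points of $S^n\setminus\{\infty\}$ as $x=(b,v)\in\mathbb R^2\times\mathbb R^{n-2}$. Put
$$V=\{|b|\le2,\ |v|\le1\},\qquad V^+=\{|b|\le3,\ |v|\le2\}.$$
With a compactly supported cut-off function $0\le\chi\le1$ equal to $1$ on $V^+$, define
$$X=-\chi(x)\bigl(\varphi(|b|^2)\,b,\ v\log4\bigr)-(1-\chi(x))\,\varphi(|x|^2)\,x .$$
This is a smooth field on $S^n$ with a source at $\infty$. Along it $|b|$ never increases, and $|x|$ decreases except at the origin and on the equator of the invariant sphere $S=\{v=0\}\cup\{\infty\}$.

Take a ball of radius $1/10$ around a point $(0,v_0)$ with $|v_0|=3$, and form the connected sum with $M$ inside it. Extend $|x|^2$ to a Morse function and $X$ to a gradient-like field whose new zeros are hyperbolic with transverse invariant manifolds. We obtain a vector field on $M$. Its time-one map $F$ has the following properties:

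- $F|_S=g_*$, and $F(b,v)=(g_*(b),v/4)$ on $V^+$;
- $V$ is an attracting block;
- an orbit that enters $V$ and does not come from $\infty$ meets $V$ only in $\{|b|\le1/10\}$.

Making the radial speed positive near the equator of $S$ gives a Morse–Smale diffeomorphism $\hat F$. The map $F^{-1}\hat F$ is supported in a small neighborhood $W$ of the equator, with closure in $\operatorname{int}V\cap\{|b|>1/2\}$.

Finally, we approximate the embedding $S^2\to S$ by an analytic one and transport the model by a diffeomorphism. So we may assume that $S$ is an analytically embedded copy of $S^2$.

### 6.2 Conjugacy invariance

We use two published results.

- *Structural stability* [16]. A diffeomorphism $C^1$-close to a Morse–Smale diffeomorphism is conjugate to it by a homeomorphism close to the identity.
- *Extension of small embeddings* [7, Thm. 5.1]. Let $C$ be a compact subset of a manifold $N$, with an open neighborhood $C'$. Every embedding $C'\to N$ close enough to the inclusion agrees on $C$ with a homeomorphism of $N$ that is close to the identity and equals the identity outside $C'$.

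**Proposition 6.1.** *There is a $C^1$-neighborhood $\mathcal U$ of $F$ with the following properties. Let $f,f'\in\mathcal U$ preserve $S$, and let $f|_S=g_L$ and $f'|_S=g_{L'}$ belong to one family as in Theorem 5.1.*

1. *The map $f$ is Kupka–Smale, has finitely many periodic points, and satisfies $A(f)=A(g_L)$.*
2. *If $L\cong L'$, then $f$ and $f'$ are conjugate.*

*Proof.* Below, "close" means arbitrarily close once $\mathcal U$ is small enough. Let $B_f=\bigcup_jf^{-j}(V)$.

*Step 1: the inner conjugacy.* Cut off the difference between $f$ and $g_L\times\frac14$ inside $V^+$, keeping it unchanged on $V$. It is $C^1$-small and vanishes on $v=0$. Since $g_L$ is $C^1$-close to the identity and fixes the south pole, its inverse is $2$-Lipschitz on $\mathbb R^2$. So Lemma B.1 applies. It gives a conjugacy from $f|_V$ into $g_L\times\frac14$ that is close to the identity and equals the identity on $S\cap V$. By iteration it extends to a conjugacy $\Psi_f\colon B_f\to\mathbb R^n$.

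In particular $\omega_f(V)=A(g_L)$. If $L\cong L'$, take $h$ from Proposition 5.2 and put
$$H_1=\Psi_{f'}^{-1}\circ(h\times\mathrm{id})\circ\Psi_f\colon B_f\to B_{f'} .$$
This conjugacy is close to the identity on $V\cap\{|b|\le2/5\}$.

*Step 2: the outer conjugacy.* The map $\hat f=f\circ F^{-1}\hat F$ is $C^1$-close to $\hat F$, so it is Morse–Smale. It equals $f$ outside $W$. Thus $f$ and $\hat f$ have the same orbits outside $B_f$. These include all connections between saddles, and the only periodic point of $f$ in $B_f$ is the sink. Together with Step 1 and the proof of Proposition 5.3, this gives statement 1.

Let $H_2$ be a conjugacy from $\hat f$ to $\hat f'$ that is close to the identity. The set $B_f$ is the basin of the north pole for $\hat f$, so $H_2(B_f)=B_{f'}$.

*Step 3: gluing.* The orbit space $N=(B_F\setminus\omega_F(V))/F$ is a closed manifold, obtained from $V\setminus\operatorname{int}F(V)$ by gluing its boundary. We identify the orbit space of $f$ with $N$ by a map close to the identity.

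The orbits of $F$ that do not come from $\infty$ form a compact subset of $N$. Choose a compact neighborhood $C$ of this set and an open neighborhood $C'$ of $C$, such that the $F$-orbits in the closure of $C'$ meet $V$ only in $\{|b|<1/3\}$. For small $\mathcal U$ two facts then hold:

- the $f$-orbits in $N\setminus\operatorname{int}C$ come from $\infty$;
- the $f$-orbits in $C'$ and those outside $B_f$ avoid $W$, and so do their images under $H_2$.

On the orbits of the second kind, $H_2f=f'H_2$. Hence $H_1^{-1}H_2$ induces an embedding $C'\to N$ close to the inclusion. By [7] it agrees on $C$ with a homeomorphism of $N$ that is close to the identity and supported in $C'$. Lift this to a homeomorphism $\Theta$ commuting with $f$, equal to $H_1^{-1}H_2$ over $C$ and to the identity off $C'$. The orbits in $C'$ converge uniformly to the sink, so $\Theta$ extends by the identity over $\omega_f(V)$.

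Define $H=H_1\Theta$ on $B_f$ and $H=H_2$ elsewhere. This is a bijection with $Hf=f'H$. It is continuous on $B_f$ and equals $H_2$ over $C$.

It remains to consider points $x_j\in B_f$, not over $C$, that converge to some $x\notin B_f$. Write $x_j=f^{-m_j}(x_j')$, where $m_j\to\infty$ and the $x_j'$ lie in a fixed compact set $E$ over $N\setminus\operatorname{int}C$. Then $x=\infty$. The orbits of $f'$ in $B_{f'}\setminus\omega_{f'}(V)$ that do not come from $\infty$ are exactly the $H_2$-images of the corresponding orbits of $f$, and the latter lie in $\operatorname{int}C$. So all points of the compact set $H(E)$ come from $\infty$, and $H(x_j)\to\infty=H(x)$. Thus $H$ is a homeomorphism. ∎

### 6.3 Analytic representatives

**Lemma 6.2.** *If the family of Theorem 5.1 is close enough to $g_*$, then there is a Borel map $L\mapsto f_L\in\mathcal U\cap\mathrm{Diff}^\omega(M)$ with $f_L|_S=g_L$.*

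*Proof.* Choose a neighborhood $\mathcal U_1$ of $F$ whose closure in $C^1(M,M)$ lies in $\mathcal U$. Each $g_L$ has a smooth extension $F_L\in\mathcal U_1$.

Embed $M$ analytically in some $\mathbb R^k$ [10]. By Cartan's theorems for real-analytic manifolds [4], $g_L$ extends to an analytic map $E\colon M\to\mathbb R^k$, and the ideal of $S$ is generated by finitely many global analytic functions $\chi_j$. Since $F_L-E$ vanishes on $S$, we can write $F_L-E=\sum a_j\chi_j$ with smooth $a_j$. Approximate the $a_j$ by polynomial maps, and compose with the analytic retraction of a tubular neighborhood of $M$. This gives an analytic extension of $g_L$ in $\mathcal U_1$.

For $m\in\mathbb N$, the maps that satisfy Cauchy estimates with constant $m$ in a fixed finite atlas form a compact set $\mathcal K_m\subset C^\infty(M,M)$. The union of these sets is the set of analytic maps. The sets
$$\{(L,f): f\in\mathcal K_m\cap\operatorname{cl}\mathcal U_1,\ f|_S=g_L\}$$
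are compact, and their projections cover $\mathrm{LO}$. A Borel set with $\sigma$-compact sections has a Borel uniformization [14, Thm. 18.18], which gives the required map. ∎

**Theorem 6.3.** *Let $M$ be $S^2$ or a closed connected real-analytic manifold of dimension at least three. There is a Borel map $L\mapsto f_L$ from $\mathrm{LO}$ to the analytic Kupka–Smale diffeomorphisms of $M$ with finitely many periodic points, such that*
$$f_L\text{ and }f_{L'}\text{ are topologically conjugate}\iff L\cong L'.$$
*Consequently, conjugacy is not Borel on any set of diffeomorphisms containing the $f_L$. Moreover, every isomorphism relation of countable structures is Borel reducible to conjugacy on $\mathrm{Diff}^\omega(M)$.*

*Proof.* On $S^2$ take $f_L=g_L$, whose only periodic points are a sink and a source. Otherwise take $f_L$ from Lemma 6.2.

Isomorphic orders give conjugate maps by Propositions 5.2 and 6.1. Conversely, $\mathsf{Ch}(f_L)=\mathsf{Ch}(g_L)$ is a conjugacy invariant, and it determines $L$ by Proposition 5.3.

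By [9], every isomorphism relation of countable structures is Borel reducible to isomorphism on $\mathrm{LO}$, and the latter is not Borel. This gives the remaining assertions. ∎

**Remark 6.4.** The construction needs a closed invariant analytic surface on which the map is a skew product over a rotation. In dimension two this surface is $M$ itself. We have treated only the sphere, and the method does not apply to surfaces of negative Euler characteristic, which carry no circle action.

## Appendix A. Table of notation

| Notation | Description | Reference |
|---|---|---|
| $g_*$ | Base skew product | Sect. 2 |
| $\Omega_\rho$ | Stein neighborhoods of $S^2$ | Lemma 2.2 |
| $\omega_f(U)$ | Attractor of the block $U$ | Sect. 3 |
| $\mathrm{Tr}(g)$ | Union of the barriers of $g$ | Def. 3.1 |
| $\mathsf s$, $\mathsf H$ | Seed of order four, hyperbolic pair | Sect. 4.3 |
| $\mathrm{LO}$ | Linear orders on $\mathbb N$ | Sect. 1 |
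| $A(f)$, $\mathsf{Ch}(f)$ | Distinguished invariant set and its attractor chain | Sect. 5.2 |

## Appendix B. Linearization in the normal direction

The following is a version of the Hartman–Grobman theorem [11] in the normally hyperbolic setting of Pugh and Shub [18]. We include a proof because the estimates are needed. On $\mathbb R^2\times\mathbb R^{n-2}$ we use the norm $\max(|b|,|v|)$.

**Lemma B.1.** *Let $G$ be a homeomorphism of $\mathbb R^2$ whose inverse is $2$-Lipschitz, and let $T(b,v)=(Gb,v/4)$. Let $e=(e_1,e_2)$ be bounded and $\epsilon$-Lipschitz, with $\epsilon<1/8$ and $e(b,0)=0$. Then there is a homeomorphism $\Phi=(p,w)$ of $\mathbb R^n$ with $\Phi\circ(T+e)=T\circ\Phi$. It is the identity on $v=0$ and satisfies*
$$|p-b|\le8\epsilon|v|,\qquad|w-v|\le\tfrac43\sup|e| .$$

*Proof.* The map $T+e$ is a homeomorphism, because $T^{-1}$ is $4$-Lipschitz. Let $x_j=(b_j,v_j)$ be the orbit of $x=(b,v)$. Then $|v_j|\le(\frac14+\epsilon)^j|v|$ for $j\ge0$. Put
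$$p(x)=\lim_{j\to\infty}G^{-j}(b_j),\qquad w(x)=v-\sum_{j\ge1}4^{1-j}e_2(x_{-j}).$$
Consecutive terms in the limit differ by at most $2^{j+1}\epsilon|v_j|$. Continuity, the estimates and the conjugacy equation follow, and so does $\Phi(b,0)=(b,0)$.

Suppose $\Phi(x)=\Phi(x')$. The same then holds along the two orbits. Put $\beta_j=|b_j-b_j'|$ and $\nu_j=|v_j-v_j'|$. By the estimates, $\nu_j$ is bounded for $j\in\mathbb Z$, and $\beta_j=O((\frac14+\epsilon)^j)$ as $j\to\infty$.

If $\beta_j>\nu_j$ for some $j$, this inequality persists, and $\beta_{i+1}\ge(\frac12-\epsilon)\beta_i$ for all $i\ge j$. That contradicts the decay. So $\beta_j\le\nu_j$ for all $j$, and therefore $\nu_{j+1}\le(\frac14+\epsilon)\nu_j$. Boundedness in negative time forces $\nu_j=0$, so $x=x'$.

Thus $\Phi$ is injective. It is proper by the estimates, so it is a homeomorphism by invariance of domain. ∎
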